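# Beyond Einstein's formula to all orders: convergent expansions of the effective viscosity, with and without separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gérard-Varet and Hillairet identified the mean $\phi^2$ correction to Einstein's formula for strongly separated spheres, assuming that a second-order effective model exists. We show that, under their geometric hypotheses alone, an exact effective model exists along subsequences and its viscosity is a convergent power series in $\phi^{1/3}$. We then remove the separation hypothesis for the standard random models. For the hard-sphere gas and for Matérn processes, with no gap between the particles, the effective viscosity is a convergent power series in $\phi$. Its first two coefficients are those of Einstein and of Batchelor and Green.

## 1. Introduction

### 1.1 Setting

The fluid has viscosity 1. Let $\mathbb S$ be the five-dimensional space of trace-free symmetric $3\times3$ matrices, with orthonormal basis $(S_\alpha)$. Let $B$ be the unit ball and $Du$ the symmetric gradient. We work in
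$$H=\{u\in L^6(\mathbb R^3)^3:\nabla u\in L^2,\ \operatorname{div}u=0\},\qquad \langle u,v\rangle=\int Du:Dv=\tfrac12\int\nabla u:\nabla v .$$
The subspace $\mathcal D=\operatorname{curl}C_c^\infty$ is dense.

Let $I$ be a union of balls. A field $u$ is *rigid on $I$* if $Du=0$ there. Let $P_I$ be the orthogonal projection of $H$ onto such fields, let $Q_I=1-P_I$, and let $W(I)$ be the range of $Q_I$.

If given forces create the flow $u$ in the pure fluid, they create the flow $P_Iu$ in the suspension. Let $u^S\in\mathcal D$ equal $Sx$ on a large ball containing the particles. Then $Sx-Q_Iu^S$ is the flow past force- and torque-free particles with strain $S$ at infinity. This is the flow studied in [GH].

For a bounded field $m$ of symmetric endomorphisms of $\mathbb S$, define $\langle A_mu,v\rangle=\int mDu:Dv$. We say that a sequence $(I_N)$ **has effective viscosity** $\mu\ge1$ if
$$P_{I_N}u\rightharpoonup A_\mu^{-1}u\qquad\text{for all }u\in H .$$

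Let $\Pi$ be the orthogonal projection of $L^2(\mathbb R^3;\mathbb S)$ onto $\{Du:u\in H\}$. It is a Fourier multiplier, and its kernel away from the origin is given by
$$S:K(x)S=-\frac3{4\pi}\Big(5\frac{(Sx\cdot x)^2}{|x|^7}-2\frac{|Sx|^2}{|x|^5}\Big).$$
Summing over the basis gives $\operatorname{tr}K(x)=0$.

### 1.2 Previous results

Gérard-Varet and Hillairet [GH] consider $N$ balls $B(x_i,a)$ in a fixed compact set, with volume fraction $\phi=N|B|a^3/|\mathcal O|$. They assume
$$\text{(H1)}\quad \frac1N\sum_i\delta_{x_i}\rightharpoonup f\,dx,\quad \operatorname{supp}f=\overline{\mathcal O};\qquad\qquad \text{(H2)}\quad \min_{i\ne k}|x_i-x_k|\ge cN^{-1/3},$$
with $\mathcal O$ smooth and bounded and $f\in C^1(\overline{\mathcal O})$. Their Theorem 1.1 is conditional. *If* the viscosity $1+\frac52|\mathcal O|f\phi+\mu_2\phi^2$ describes the flow up to $o(\phi^2)$, then $|\mathcal O|^{-1}\int\mu_2S:S=\lim\mathcal V_N$. By [GH, Lemma 2.2], their functional is
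$$\mathcal V_N=\frac{25|\mathcal O|}4\Big(\int\Pi(fS):fS-\frac1{N^2}\sum_{i\ne k}S:K(x_i-x_k)S\Big).$$

The strongest later results known to me are the following.

* Gérard-Varet and Mecherbet [GM] assume (H2) and the convergence of a localized version of $\mathcal V_N$. They justify the second-order model with error $O(\phi^{7/3})$.
* Gérard-Varet [G] proves the Batchelor–Green formula [BG] with error $O(\phi^{5/2})$. He considers stationary processes with decaying correlations and a uniform gap between particles.
* Duerinckx and Gloria [DG3] prove Einstein's formula even for particles that may touch. Beyond first order they assume a uniform gap, and they obtain asymptotic cluster expansions to every order under quantitative mixing. They prove convergence for families obtained from one fixed separated process by random deletion or by dilation.
* Duerinckx and Gloria [DG4] prove qualitative homogenization without a gap, under moment bounds on cluster sizes.

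For the related conductivity problem with finite contrast, analyticity is known under Bernoulli deletion [DG1]. For Poisson inclusions, [DG2] obtains Gevrey regularity of order 2 in the intensity.

### 1.3 New results

**Theorem 1.** *Assume (H1) and (H2); no regularity of $f$ is needed. There are $\phi_0,C>0$, depending only on $c$ and $|\mathcal O|$, with the following property. Every subsequence has a further subsequence along which, for all $\phi\in(0,\phi_0)$ simultaneously, the suspension has effective viscosity*
$$\mu(x,\phi)=1+\tfrac52|\mathcal O|f(x)\,\phi+\mu_2(x)\,\phi^2+\sum_{k\ge8}m_k(x)\,\phi^{k/3},\qquad \|\mu_2\|_\infty\le C,\quad\|m_k\|_\infty\le C^k .$$
*The coefficients vanish outside $\overline{\mathcal O}$, and for $u,v\in\mathcal D$,*
$$\int\mu_2Du:Dv=\frac{25|\mathcal O|^2}4\Big(\int\Pi(fDu):fDv-\lim_N\frac1{N^2}\sum_{i\ne k}Dv(x_i):K(x_i-x_k)Du(x_k)\Big).\tag{1}$$
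*In particular, $\lim\mathcal V_N$ exists along the subsequence and equals $|\mathcal O|^{-1}\int\mu_2S:S$.*

So the effective model assumed in [GH] always exists along subsequences, to all orders. Under the hypothesis of [GM], formula (1) gives the same $\mu_2$ for all subsequences. Every limit point of $P_{I_N}u$ is then within $C\phi^{8/3}\|u\|$, in $H$, of the solution of the second-order model. The exponent $8/3$ is optimal (Remark 8).

For the second theorem, the particles are unit balls centred at the points of one of the following processes $\omega$, with parameter $z>0$.

* **(G)** The Gibbs process with activity $z$ and pair Boltzmann factor $g(|x-y|)$. Here $g\ge0$ is bounded and measurable, $g=0$ on $[0,2]$, and $g=1$ on $(r_0,\infty)$. The **hard-sphere gas** is the case $g=1_{r>2}$.
* **(M)** The Matérn I or II thinning of a Poisson process of intensity $z$, with exclusion distance $r_0\ge2$. In type I, a point is deleted if another point lies within distance $r_0$. In type II, the points have independent uniform ages, and a point is deleted if an older point lies within distance $r_0$. Here we put $g=1_{r>r_0}$.

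Let $\phi=\phi(z)$ be the volume fraction. For a finite set $Y$ of centres, let $I(Y)$ be the union of the corresponding unit balls and put
$$F(Y)=\frac15\sum_\alpha\|Q_{I(Y)}u^{S_\alpha}\|^2 .$$
The two-sphere function $J$ is defined by $F(\{x,y\})=5|B|\,(1+J(|x-y|))$.

**Theorem 2.** *For each of these models there are $\phi_0,C>0$ and real numbers $c_k$, with $|c_k|\le C^k$, such that the following holds for $\phi<\phi_0$. Let $\mathcal O$ be bounded and open, with $|\partial\mathcal O|=0$. Almost surely, as $\varepsilon\to0$, the balls of radius $\varepsilon$ centred at $\varepsilon\omega\cap\mathcal O$ have effective viscosity equal to $1$ outside $\mathcal O$ and to*
$$\bar\mu(\phi)=1+\tfrac52\phi+\sum_{k\ge2}c_k\phi^k$$
*inside $\mathcal O$. Moreover, $J(r)=O(r^{-6})$ and*
$$c_2=\frac52+\frac{15}2\int_2^\infty J(r)g(r)r^2\,dr .$$

To my knowledge, this is the first proof of the Batchelor–Green formula without a gap, and the convergence of the series for these models is new even with a gap. The radii of convergence obtained here are small, and I do not try to optimize them.

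The main new tool is Theorem 3, a bound on averages of orthogonal projections with complex weights. Its proof uses the Kotecký–Preiss theorem [KP] and writes a disorder average as a single matrix element, as in Mookerjee's augmented-space formalism [Mo]. The use of projections for suspensions goes back to Luke [L]. Section 4 adapts the oscillating test functions of Murat and Tartar [MT].

## 2. Averages of projections with complex weights

Fix an integer $r\ge1$. Two sites $q,q'\in\mathbb Z^3$ are *adjacent* if $|q-q'|_\infty\le r$. A *polymer* $\gamma$ is a finite nonempty multiset of sites with connected support. Its size $|\gamma|$ is counted with multiplicity.

We write $\gamma\not\sim\gamma'$ if some site of $\gamma$ is adjacent to some site of $\gamma'$. In particular, $\gamma\not\sim\gamma$. A set $\Gamma$ of polymers is *compatible* if no two distinct members are so related.

By the standard count of lattice animals, there is $\Delta=\Delta(r)$ such that at most $\Delta^n$ polymers of size $n$ contain a site adjacent to a given site.

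**Theorem 3.** *For each $L\ge1$ there is $\epsilon=\epsilon(L,r)>0$ with the following property. Let $\mathcal P$ be a finite set of polymers, and let $(W_\gamma)_{\gamma\in\mathcal P}$ be closed subspaces of a Hilbert space $H$. Assume that, for all $w_\gamma\in W_\gamma$,*
$$\Big\|\sum_{\gamma\in\mathcal P}w_\gamma\Big\|^2\le\sum_{\gamma\in\mathcal P}L^{2|\gamma|}\|w_\gamma\|^2,\tag{2}$$
$$\Big\|\sum_{\gamma\in\Gamma}w_\gamma\Big\|^2\ge\sum_{\gamma\in\Gamma}L^{-2|\gamma|}\|w_\gamma\|^2\qquad\text{for every compatible }\Gamma\subset\mathcal P.\tag{3}$$
*Let $Q_\Gamma$ be the orthogonal projection onto $\sum_{\gamma\in\Gamma}W_\gamma$. Let $\zeta(\gamma)\in\mathbb C$ satisfy $|\zeta(\gamma)|\le\epsilon^{|\gamma|}$, and put $\zeta^\Gamma=\prod_{\gamma\in\Gamma}\zeta(\gamma)$. Then, with sums over compatible $\Gamma\subset\mathcal P$,*
$$Z:=\sum_\Gamma\zeta^\Gamma\ne0\qquad\text{and}\qquad\Big\|\frac1Z\sum_\Gamma\zeta^\Gamma Q_\Gamma\Big\|\le2 .$$

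The bound does not depend on $\mathcal P$, although $\sum|\zeta^\Gamma|/|Z|$ may grow exponentially with the volume.

**Proof.** We complexify $H$ if necessary. Choose $\beta$ so large that
$$\Delta e^{1-\beta/3}\le\tfrac12,\qquad \exp(6ne^{-\beta n/6})-1\le\tfrac1{20}L^{-2n}\quad\text{for all }n\ge1.\tag{4}$$
Then choose $\epsilon$ with $\Delta\epsilon e^{1+\beta}\le\frac12$.

*Step 1: the cluster expansion.* We have $\sum_{\gamma'\not\sim\gamma}|\zeta(\gamma')|e^{(1+\beta)|\gamma'|}\le|\gamma|$ for every $\gamma$. This is the hypothesis of the theorem of [KP], whose conclusion is the following.

Let $\mathcal X$ be the family of nonempty sets $X\subset\mathcal P$ that are connected for $\not\sim$. Put $\|X\|=\sum_{\gamma\in X}|\gamma|$, and write $X\not\sim\gamma$ if $\gamma'\not\sim\gamma$ for some $\gamma'\in X$. There are numbers $\Phi(X)$, $X\in\mathcal X$, such that for all $\mathcal Y\subset\mathcal P$ and $\gamma\in\mathcal P$,
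$$Z(\mathcal Y):=\sum_{\Gamma\subset\mathcal Y\text{ compatible}}\zeta^\Gamma=\exp\sum_{X\subset\mathcal Y}\Phi(X),\qquad\sum_{X\not\sim\gamma}|\Phi(X)|e^{\beta\|X\|}\le|\gamma|.\tag{5}$$
In particular, $Z\ne0$ and $|\Phi(X)|\le1$.

Let $\mathcal X_\gamma=\{X\in\mathcal X:X\not\sim\gamma,\ \|X\|\ge|\gamma|\}$. For $X\in\mathcal X_\gamma$, the union $A$ of the supports of its members is connected, with $A\not\sim\gamma$ and $|A|\le\|X\|$. Splitting $e^{-\beta\|X\|}$ into three equal factors gives
$$\sum_{X\in\mathcal X_\gamma}e^{-\beta\|X\|}\le e^{-\beta|\gamma|/3}\sum_{A\not\sim\gamma}e^{-\beta|A|/3}\prod_{\operatorname{supp}\gamma'\subset A}\big(1+e^{-\beta|\gamma'|/3}\big)\le|\gamma|e^{-\beta|\gamma|/3}.$$
Here (4) was used first to bound the product by $e^{|A|}$, and then to sum over $A$. By Cauchy–Schwarz and (5),
$$\sum_{X\in\mathcal X_\gamma}|\Phi(X)|^{1/2}\le|\gamma|e^{-\beta|\gamma|/6}.\tag{6}$$

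*Step 2: independent variables.* For $\eta\in\{0,1\}^{\mathcal X}$, put
$$\pi(\eta)=\prod_{\eta_X=0}e^{-\Phi(X)}\prod_{\eta_X=1}\big(1-e^{-\Phi(X)}\big),\qquad\mathcal U(\eta)=\bigcup_{\eta_X=1}X\subset\mathcal P .$$
By (5), for every $\mathcal Y\subset\mathcal P$,
$$\sum_{\eta:\ \mathcal U(\eta)\subset\mathcal Y}\pi(\eta)=\prod_{X\not\subset\mathcal Y}e^{-\Phi(X)}=\frac{Z(\mathcal Y)}Z .$$
By Möbius inversion, the total weight of $\{\mathcal U=\Gamma\}$ is $\zeta^\Gamma/Z$ if $\Gamma$ is compatible, and zero otherwise.

We are therefore free to modify $\mathcal U$ whenever it is incompatible, provided the result is a function of $\mathcal U$. We give priority to large polymers. Set $\kappa_\gamma(\eta)=1$ if $\gamma\in\mathcal U(\eta)$ and no other $\gamma'\in\mathcal U(\eta)$ satisfies both $\gamma'\not\sim\gamma$ and $|\gamma'|\ge|\gamma|$. Otherwise set $\kappa_\gamma(\eta)=0$.

The set $\Gamma(\eta)=\{\gamma:\kappa_\gamma(\eta)=1\}$ is compatible and depends only on $\mathcal U(\eta)$. It equals $\mathcal U(\eta)$ when the latter is compatible. Hence
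$$\frac1Z\sum_\Gamma\zeta^\Gamma Q_\Gamma=\sum_\eta\pi(\eta)Q_{\Gamma(\eta)}.\tag{7}$$
Because of the priority rule, $\kappa_\gamma$ depends only on $(\eta_X)_{X\in\mathcal X_\gamma}$.

*Step 3: complex rotations.* Let $c_X=e^{-\Phi(X)/2}$, and let $s_X$ be a square root of $1-e^{-\Phi(X)}$. On $\mathfrak F=\ell^2(\{0,1\}^{\mathcal X})=\bigotimes_X\mathbb C^2$, define
$$M=\bigotimes_XM_X,\qquad M_X=\begin{pmatrix}c_X&-s_X\\ s_X&c_X\end{pmatrix}.$$
The inverse of $M$ is its transpose, and $\|M_X^{\pm1}-1\|\le|c_X-1|+|s_X|\le3|\Phi(X)|^{1/2}$.

We identify an operator-valued function $Y(\eta):H_1\to H_2$ with the block-diagonal operator $H_1\otimes\mathfrak F\to H_2\otimes\mathfrak F$, and set $\widehat Y=M^{-1}YM$. This operation respects products and inverses. The $(0,0)$ block of $\widehat Y$ is
$$\sum_\eta M_{\eta,0}^2\,Y(\eta)=\sum_\eta\pi(\eta)Y(\eta).\tag{8}$$

The factors $M_X$ with $X\notin\mathcal X_\gamma$ commute with $\kappa_\gamma$. So (4) and (6) give
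$$\|\widehat\kappa_\gamma-\kappa_\gamma\|\le\prod_{X\in\mathcal X_\gamma}\big(1+3|\Phi(X)|^{1/2}\big)^2-1\le\tfrac1{20}L^{-2|\gamma|}.\tag{9}$$

*Step 4: perturbation.* Let $\mathcal W=\bigoplus_{\gamma\in\mathcal P}W_\gamma$ be the external Hilbert direct sum. Define $T(\eta):\mathcal W\to H\oplus\mathcal W$ by
$$Tw=\Big(\sum_\gamma L^{|\gamma|}\kappa_\gamma w_\gamma,\ \big((1-\kappa_\gamma)w_\gamma\big)_\gamma\Big).$$
By (3), $\|Tw\|\ge\|w\|$. The range of $T(\eta)$ is
$$\Big(\sum_{\gamma\in\Gamma(\eta)}W_\gamma\Big)\oplus\bigoplus_{\gamma\notin\Gamma(\eta)}W_\gamma .$$
Thus the $H\to H$ block of the projection $\mathcal Q=T(T^*T)^{-1}T^*$ is $Q_{\Gamma(\eta)}$. By (7) and (8), it suffices to prove $\|\widehat{\mathcal Q}\|\le2$.

Inequality (2) also holds for $w_\gamma\in W_\gamma\otimes\mathfrak F$, by summing over $\eta$. With (9), it yields
$$\|(\widehat T-T)w\|^2\le\sum_\gamma(L^{4|\gamma|}+1)\|\widehat\kappa_\gamma-\kappa_\gamma\|^2\|w_\gamma\|^2\le\tfrac1{100}\|w\|^2 .$$
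The adjoint of $\widehat{T^*}-T^*$ has the same form, with $(\widehat\kappa_\gamma-\kappa_\gamma)^*$ in place of $\widehat\kappa_\gamma-\kappa_\gamma$. So it obeys the same bound.

Write $T=V|T|$, where $V$ is an isometry and $|T|\ge1$. Then
$$\widehat T=(V+E_1)|T|,\qquad\widehat{T^*}=|T|(V^*+E_2),\qquad\|E_1\|,\|E_2\|\le\tfrac1{10}.$$
The factors $|T|$ cancel in $\widehat{\mathcal Q}$, leaving
$$\widehat{\mathcal Q}=(V+E_1)\big[(V^*+E_2)(V+E_1)\big]^{-1}(V^*+E_2).$$
The bracket is within $0.21$ of the identity. Hence $\|\widehat{\mathcal Q}\|\le1.21/0.79<2$. ∎

## 3. Facts about Stokes flows

**Vector potentials.** On a ball, every divergence-free $u\in H^1$ can be written $u=\operatorname{curl}\Psi$, with $\Psi\in H^2$ depending linearly and continuously on $u$. To see this, extend $u$ to a compactly supported divergence-free field by Bogovskii's operator and apply the Biot–Savart law. If the ball has radius $\varrho$ and $u$ has mean zero, scaling and Poincaré's inequality give, on that ball,
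$$\sum_{k\le2}\varrho^{k-2}\|\nabla^k\Psi\|_{L^2}\le C\|\nabla u\|_{L^2}.\tag{10}$$

**Clusters.** Fix $C_0\ge2$. A *cluster at scale $a$* consists of an integer $n_\gamma\ge1$, a point $x_\gamma$, and a union $I_\gamma$ of balls of radius $a$, such that
$$U_\gamma:=I_\gamma+B(0,a)\ \subset\ B_\gamma:=B(x_\gamma,C_0n_\gamma a).$$
Mollifying the indicator of $I_\gamma+B(0,a/2)$ gives a cut-off $\chi_\gamma\in C_c^\infty(U_\gamma)$ that equals 1 near $I_\gamma$ and satisfies $|\nabla^k\chi_\gamma|\le C_ka^{-k}$. The gaps inside a cluster play no role in these bounds.

**The Gram operator.** The space $\mathcal E=\{Du|_B:u\in H\}$ is closed in $L^2(B;\mathbb S)$, by Korn's inequality and divergence-free extension. Define $j_0:\mathcal E\to H$ by $j_0^*u=Du|_B$. Since $j_0^*$ is onto, $G=j_0^*j_0$ is invertible.

The classical flow around one sphere [GM, §2] has disturbance $-\frac52j_0S$, which equals $-Sx$ in $B$. Therefore
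$$GS=\tfrac25S\qquad\text{for constant }S\in\mathbb S.\tag{11}$$

For disjoint balls $B(x_i,a)$, $1\le i\le N$, with union $I$, define $j:\mathcal E^N\to H$ by
$$j^*u=\big(a^{3/2}Du(x_i+a\,\cdot)\big)_i .$$
Then $\|j\|\le1$, and $\ker j^*$ consists of the fields rigid on $I$. By scaling, $j^*j=G+\mathcal K$, where $G$ acts diagonally and
$$\langle\sigma,\mathcal K\sigma'\rangle=a^3\sum_{i\ne k}\int_B\int_B\sigma_i(y):K\big(x_i-x_k+a(y-y')\big)\sigma'_k(y')\,dy\,dy'.\tag{12}$$
Whenever $G+\mathcal K$ is invertible,
$$Q_I=j(G+\mathcal K)^{-1}j^*.\tag{13}$$

The next lemma recovers a viscosity from its operator.

**Lemma 4.** *There is an absolute constant $C$ such that, for every open set $V$,*
$$\|m\|_{L^\infty(V)}\le C\sup\big\{|\langle A_mu,u\rangle|:u\in\mathcal D,\ \operatorname{supp}u\subset V,\ \|u\|\le1\big\}.$$

**Proof.** Call the supremum $s$. Test with $u=k^{-2}\operatorname{curl}(\theta(x)\sin(k\xi\cdot x)\,e)$, where $\theta\in C_c^\infty(V)$, and let $k\to\infty$. We obtain $|m(x)S:S|\le s|S|^2$ almost everywhere in $V$, for every $S=\xi\otimes\xi'+\xi'\otimes\xi$ with $\xi\perp\xi'$.

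By equivalence of norms, it remains to show that a quadratic form on $\mathbb S$ vanishing on these matrices is zero. In any orthonormal frame, such a form vanishes at $\operatorname{diag}(1,-1,0)$, $\operatorname{diag}(1,0,-1)$ and $\operatorname{diag}(0,1,-1)$. These span three distinct lines in the plane of trace-free diagonal matrices, so the form vanishes on that plane. Every $S\in\mathbb S$ is diagonal in some frame. ∎

## 4. A homogenization criterion

Call $(I_N)$ *admissible* if $I_N\subset\bigcup_\gamma I_\gamma$ for a family of clusters at scale $a=a_N\to0$, such that the $U_\gamma$ are disjoint and
$$\varpi_N=\sum_\gamma n_\gamma^6\,1_{B_\gamma}\quad\text{is bounded in }L^2_{\rm loc}.$$
Each $B_\gamma$ containing $x$ covers a fixed fraction of $B(x,a)$. Hence $\varpi_N(x)\le Ca^{-3/2}\|\varpi_N\|_{L^2(B(x,a))}$, and
$$a^2\varpi_N\to0\quad\text{locally uniformly}.\tag{14}$$
In particular, the balls $B_\gamma$ that meet a given compact set have radii $o(1)$. Throughout this section, $(I_N)$ is admissible.

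**Lemma 5.** *Let $\theta\in C_c^\infty$, and let $w_N\rightharpoonup0$ in $H^1_{\rm loc}$ be divergence-free. For large $N$ there are fields $[\theta w_N]\in H$, supported within distance $o(1)$ of $\operatorname{supp}\theta$, such that*
$$\|D[\theta w_N]-\theta Dw_N\|_{L^2}\to0,\qquad D[\theta w_N]=\theta(x_\gamma)Dw_N\ \text{ on each }I_\gamma .$$
*In particular, $[\theta w_N]\rightharpoonup0$ in $H$.*

**Proof.** On an open ball $B'$ containing $\operatorname{supp}\theta$, write $w_N=\operatorname{curl}\Psi_N$ with $\Psi_N\rightharpoonup0$ in $H^2(B')$. Then $\Psi_N\to0$ in $W^{1,4}(B')$.

If $B_\gamma$ meets $\operatorname{supp}\theta$, let $h_\gamma$ be $(\theta-\theta(x_\gamma))\Psi_N$ minus the affine function for which $h_\gamma$ and $\nabla h_\gamma$ have mean zero on $B_\gamma$. Otherwise let $h_\gamma=0$. Define
$$[\theta w_N]=\operatorname{curl}\Big(\theta\Psi_N-\sum_\gamma\chi_\gamma h_\gamma\Big).$$
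Near $I_\gamma$, this is $\theta(x_\gamma)w_N$ plus a constant.

Applying Poincaré's inequality twice on each $B_\gamma$ gives
$$\sum_\gamma\|\nabla^2(\chi_\gamma h_\gamma)\|_{L^2}^2\le C\sum_\gamma n_\gamma^4\|\nabla^2h_\gamma\|^2_{L^2(B_\gamma)}\le C\int_{B'}\varpi_N\big(a^2|\nabla^2\Psi_N|^2+|\nabla\Psi_N|^2+|\Psi_N|^2\big).$$
This tends to zero by (14) and Cauchy–Schwarz. Finally, $D\operatorname{curl}(\theta\Psi_N)-\theta Dw_N$ involves only $\Psi_N$ and $\nabla\Psi_N$, so it tends to zero in $L^2$. ∎

Let $\Psi_S(x)=\frac13(Sx)\times x$, so that $\operatorname{curl}\Psi_S=Sx$. The field
$$b_N^S=Sx-\sum_\gamma\operatorname{curl}\big(\chi_\gamma\Psi_S(\cdot-x_\gamma)\big)\tag{15}$$
is constant near each $I_\gamma$. It satisfies $|\nabla b^S_N|^2\le C(1+\varpi_N)|S|^2$ and $|b^S_N-Sx|^2\le Ca^2\varpi_N|S|^2$. Hence $b_N^S\rightharpoonup Sx$ in $H^1_{\rm loc}$.

Call $(w_N)$ a *null sequence* if $w_N$ is divergence-free, rigid on $I_N$, and tends weakly to zero in $H^1_{\rm loc}$.

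**Proposition 6.** *Let $\mu$ be a bounded symmetric field. Suppose there are divergence-free fields $v_N^\alpha$, rigid on $I_N$, with $v_N^\alpha\rightharpoonup S_\alpha x$ in $H^1_{\rm loc}$, such that:*

*(i) $Dv_N^\alpha:Dv_N^{\alpha'}\to\mu S_\alpha:S_{\alpha'}$ in distributions;*

*(ii) $\int\theta\,Dv_N^\alpha:Dw_N\to0$ for every null sequence $(w_N)$ and every $\theta\in C_c^\infty$.*

*Then $\mu\ge1$, and $(I_N)$ has effective viscosity $\mu$.*

**Proof.** Weak lower semicontinuity gives $\mu\ge1$.

Let $\psi=\operatorname{curl}\Psi\in\mathcal D$ and $\psi_\alpha=D\psi:S_\alpha$. Let $p_\gamma$ be the Taylor polynomial of degree two of $\Psi$ at $x_\gamma$. Define
$$\psi_N=\psi-\sum_\gamma\operatorname{curl}\Big(\chi_\gamma\big(\Psi-p_\gamma+\Psi_{D\psi(x_\gamma)}(\cdot-x_\gamma)\big)\Big)+\sum_\alpha\big[\psi_\alpha(v_N^\alpha-b_N^{S_\alpha})\big].$$
The first two terms together form a rigid motion near each $I_\gamma$. Their strain differs from $\sum_\alpha\psi_\alpha Db_N^{S_\alpha}$ by at most $Ca\sum_\gamma n_\gamma^3 1_{U_\gamma}$, and the difference is supported in a fixed compact set. By (14) and Lemma 5, $\psi_N\in H$ is rigid on $I_N$ and
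$$D\psi_N-\sum_\alpha\psi_\alpha Dv_N^\alpha\to0\quad\text{in }L^2 .$$
It follows that $\psi_N\rightharpoonup\psi$. By (i), $\langle\psi_N,\psi_N'\rangle\to\langle A_\mu\psi,\psi'\rangle$ for $\psi,\psi'\in\mathcal D$. By (ii), $\langle\psi_N,w_N\rangle\to0$ for null sequences in $H$.

Now suppose that $P_{I_N}u\rightharpoonup\bar u$ along a subsequence, and fix $\psi\in\mathcal D$. Approximate $\bar u$ in $H$ by elements of $\mathcal D$ and apply the construction to them. Since $\mu$ is bounded, a diagonal choice gives fields $\bar u_N$, rigid on $I_N$, with
$$\bar u_N\rightharpoonup\bar u,\qquad \langle\psi_N,\bar u_N\rangle\to\langle A_\mu\psi,\bar u\rangle .$$
The sequence $P_{I_N}u-\bar u_N$ is null, so
$$\langle\psi,u\rangle=\lim\langle\psi_N,u\rangle=\lim\langle\psi_N,P_{I_N}u\rangle=\lim\langle\psi_N,\bar u_N\rangle=\langle A_\mu\psi,\bar u\rangle .$$
Thus $\bar u=A_\mu^{-1}u$. ∎

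## 5. Proof of Theorem 1

Put $t=\phi^{1/3}$ and $\ell=(|\mathcal O|/(N|B|))^{1/3}$, so that $a=t\ell$. Put $\rho=|\mathcal O|f$, which is bounded by (H2). Constants in this section depend only on $c$ and $|\mathcal O|$.

*Step 1: analyticity, uniformly in $N$.* The kernel $K$ is real analytic and homogeneous of degree $-3$. So the term of degree $n$ in the Taylor series of $h\mapsto K(x+h)$ is bounded by $C^{n+1}|h|^n|x|^{-3-n}$. Expanding (12) for small $t$ gives
$$\mathcal K(t)=\sum_{n\ge0}t^{3+n}\mathcal K_n,$$
where the $(i,k)$ block of $\mathcal K_n$ has norm at most $C^{n+1}(\ell/|x_i-x_k|)^{3+n}$.

For $n\ge1$, (H2) and Schur's test give $\|\mathcal K_n\|\le C^n$. To bound $\mathcal K_0$, fix one small real $t>0$ and use $\|\mathcal K(t)\|=\|j^*j-G\|\le2$. This gives $\|\mathcal K_0\|\le C$. Hence $(G+\mathcal K(t))^{-1}$ is holomorphic and bounded on a complex disc $|t|<t_0$ that does not depend on $N$.

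*Step 2: passage to the limit.* For $u\in\mathcal D$, let $s_N(u)=(\ell^{3/2}Du(x_i))_i\in\mathcal E^N$. Then $\|j^*u-t^{3/2}s_N(u)\|\to0$, and by (H1),
$$\|s_N(u)\|^2\to\int\rho|Du|^2\le C\|u\|^2.$$
Consider the holomorphic functions
$$q_N(t;u,v)=t^3\big\langle(G+\mathcal K(t))^{-1}s_N(u),s_N(v)\big\rangle .$$
They satisfy $\limsup_N|q_N|\le C|t|^3\|u\|\|v\|$.

Apply Montel's theorem and a diagonal argument over a countable dense subset of $\mathcal D$. We obtain one subsequence along which $q_N(t;u,v)\to\langle Q(t)u,v\rangle$, locally uniformly in $t$, for all $u,v\in\mathcal D$. The operator $Q(t)$ is holomorphic and $\|Q(t)\|\le C|t|^3$. By (13), $Q_{I_N}\to Q(t)$ weakly for each real $t\in(0,t_0)$.

Decrease $t_0$ so that $\|Q(t)\|\le\frac12$, and put $A(t)=(1-Q(t))^{-1}$.

*Step 3: the limit is a local viscosity.* Fix a small real $t>0$. By (H2), the sequence $(I_N)$ is admissible, with single balls as clusters and $\varpi_N\le C$. Put
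$$v_N^\alpha=S_\alpha x-u^{S_\alpha}+P_{I_N}A(t)u^{S_\alpha}.$$
These fields are rigid on $I_N$ and converge weakly to $S_\alpha x$.

If $(w_N)$ is null, then $[\theta w_N]$ is rigid on $I_N$. Therefore
$$\int\theta Dv_N^\alpha:Dw_N=\int(S_\alpha-Du^{S_\alpha}):D[\theta w_N]+\langle A(t)u^{S_\alpha},[\theta w_N]\rangle+o(1)\to0 .$$
This is condition (ii). Take $w_N=v_N^\alpha-b_N^{S_\alpha}$ in it and use $|Db_N^{S_\alpha}|\le C$. We get $\limsup\int\theta|Dv_N^\alpha|^2\le C\int\theta$ for all $\theta\ge0$. So (i) holds along a further subsequence, with some bounded $\mu$.

Proposition 6 now gives $A(t)=A_\mu$. Since $A(t)$ was defined before the last extraction, $\mu$ is the effective viscosity along the subsequence of Step 2.

By Lemma 4, $m\mapsto A_m$ is an isomorphism onto a closed space of operators. This space contains $A(t)$ for all small $t>0$, so it contains every Taylor coefficient of $A(t)$. Cauchy's estimates give
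$$\mu=1+\sum_{k\ge3}m_kt^k,\qquad\|m_k\|_\infty\le C^k .$$
If $u\in\mathcal D$ is supported outside $\overline{\mathcal O}$, then $\|s_N(u)\|\to0$, so $A(t)u=u$. By Lemma 4, the $m_k$ vanish outside $\overline{\mathcal O}$.

*Step 4: the first coefficients.* By (11), $G^{-1}s_N(u)=\frac52s_N(u)$. The matrix elements of $\mathcal K_1$ between constants vanish, because $\int_B\int_B(y-y')\,dy\,dy'=0$. Hence
$$\langle Q(t)u,v\rangle=\tfrac52t^3\int\rho Du:Dv-\tfrac{25}4t^6\lim_N\frac{|\mathcal O|^2}{N^2}\sum_{i\ne k}Dv(x_i):K(x_i-x_k)Du(x_k)+O(t^8).$$
The limit exists because the Taylor coefficients of $q_N$ converge.

In particular, $DQ(t)u=\frac52t^3\Pi(\rho Du)+O(t^6)$. Substituting into $A=1+Q+Q^2+O(t^9)$ gives $m_3=\frac52\rho$ and $m_4=m_5=m_7=0$. It also gives (1) for $\mu_2:=m_6$. Taking $u=v=u^S$ yields the statement about $\mathcal V_N$. ∎

**Remark 7.** The mean second-order coefficient of an effective model is determined by the flow outside the suspension [GH, §2.1]. So under the hypothesis of [GH, Theorem 1.1], all subsequences in Theorem 1 give the same value of $\lim\mathcal V_N$, and that theorem is recovered.

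**Remark 8 (optimality of $8/3$).** The next term in Step 4 is
$$\int m_8S:S=-\tfrac54|B||\mathcal O|\lim_N\frac1N\sum_{i\ne k}S:K'\Big(\frac{x_i-x_k}\ell\Big)S,$$
where $K'$ is the Laplacian of $K$ and is homogeneous of degree $-5$.

For $S=\operatorname{diag}(1,-1,0)$, the function $S:KS$ contains a nonzero spherical harmonic of degree four. Being homogeneous of degree $-3$, it is not harmonic. Choose $e$ with $S:K'(e)S\ne0$, and fill $\mathcal O$ with rescaled copies of $\mathbb Z^3+\{0,\delta e\}$. The limit above is then a nonzero multiple of $\delta^{-5}S:K'(e)S+O(1)$. So $m_8\ne0$ for small fixed $\delta$.

## 6. Proof of Theorem 2

We use the following classical facts, valid for small $z$. For (G) they follow from [R, Chapter 4]. For (M) they follow directly from the construction.

* The process is isometry invariant and ergodic. In case (G), it is the limit of the finite-volume Gibbs measures on bounded local observables.
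* The correlation functions satisfy $\rho_n\le(Cz)^n$, and $\rho_2(x,y)=z^2g(|x-y|)+O(z^3)$ uniformly.
* The function $\phi(z)=|B|\rho_1=|B|z+O(z^2)$ is analytic at $0$. Hence $z$ is an analytic function of $\phi$.

Fix an integer $r\ge\max(r_0,4)$, and associate the cube $q+[0,1)^3$ with each site $q\in\mathbb Z^3$. Points in non-adjacent cubes are at distance greater than $r$.

### 6.1 Existence of the effective viscosity

This subsection is a whole-space version of the homogenization theorem of [DG4]. We derive it from Proposition 6.

*Clusters.* Join points of $\omega$ at distance at most 4. Each unit cube contains at most one point. So a given cube meets a component with at least $n$ points with probability at most $(C\Delta z)^n$.

For small $z$, the components are therefore finite. They define clusters at scale 1 with disjoint $U_\gamma$, where $n_\gamma$ is the number of points and $x_\gamma$ is the lexicographically first point.

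At most $Cn^3$ clusters of size $n$ have $0\in B_\gamma$, and there is such a cluster with probability at most $Cn^3(C\Delta z)^n$. Thus the stationary field $\varpi=\sum n_\gamma^61_{B_\gamma}$ satisfies $\mathbb E\varpi^2<\infty$. By the ergodic theorem, the rescaled configurations are almost surely admissible.

*Correctors.* Minimize $\mathbb E|Dv|^2$ over stationary square-integrable gradients $\nabla v$ with $\operatorname{div}v=0$, $\mathbb E\nabla v=S$, and $v$ rigid on all particles. This class is closed and affine. It contains the gradient of (15) with $a=1$. Differences of its elements satisfy Korn's identity $\mathbb E|\nabla\psi|^2=2\,\mathbb E|D\psi|^2$.

Hence there is a unique minimizer $\nabla v^S$, and it is linear in $S$. Since $\mathbb S$ is irreducible under rotations, isotropy gives a scalar $\bar\mu\ge1$ with
$$\mathbb E\,Dv^S:Dv^{S'}=\bar\mu\,S:S'.$$

We claim that, almost surely,
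$$\int Dv^S:Dw=0\quad\text{for all compactly supported }w\in H\text{ that are rigid on all particles}.\tag{16}$$
Fix a closed ball. Let $w(\cdot;\omega)$ be the Riesz representative of this functional on the space of such fields supported in that ball. It is measurable in $\omega$, being the limit of the solutions of the problems with penalty $k\int_{I(\omega)}|Dw|^2$. Also $\mathbb E\|w\|^2<\infty$.

The field $\tilde w(x)=\int w(x-y;\omega-y)\,dy$ is stationary and square integrable, as is its gradient. It is divergence-free and rigid on all particles, so it is an allowed variation. By minimality and stationarity,
$$0=\mathbb E\,Dv^S:D\tilde w=\mathbb E\int Dv^S:Dw=\mathbb E\|w\|^2 .$$
Taking a sequence of balls exhausting $\mathbb R^3$ proves (16).

*Restriction to $\mathcal O$.* Let $I_\varepsilon$ be the union of the balls in the theorem. For suitable additive constants, the ergodic theorem gives $v_\varepsilon:=\varepsilon v^S(\cdot/\varepsilon)+\text{const}\rightharpoonup Sx$.

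Let $b_\varepsilon$ be the field (15) for the full rescaled configuration. Let $b'_\varepsilon$ be the same field with the sum restricted to clusters that have a particle centre in $\mathcal O$. Then $Db'_\varepsilon=1_{\mathcal O}Db_\varepsilon+1_{\mathcal O^c}S$ outside an $o(1)$-neighbourhood of $\partial\mathcal O$. Both sides are bounded in $L^4_{\rm loc}$, so their difference tends to zero in $L^2$.

Choose $\theta_k\in C_c^\infty(\mathcal O)$ with $0\le\theta_k\uparrow1_{\mathcal O}$, and put
$$v'_\varepsilon=b'_\varepsilon+[\theta_k(v_\varepsilon-b_\varepsilon)],\qquad e_\varepsilon=1_{\mathcal O}Dv_\varepsilon+1_{\mathcal O^c}S .$$
The field $v'_\varepsilon$ is rigid on $I_\varepsilon$, and the ergodic theorem gives
$$\limsup_{\varepsilon\to0}\|Dv'_\varepsilon-e_\varepsilon\|_{L^2}^2\le C\int_{\mathcal O}(1-\theta_k)^2 .$$
Let $k=k(\varepsilon)\to\infty$ slowly. Then $Dv'_\varepsilon-e_\varepsilon\to0$ in $L^2$ and $v'_\varepsilon\rightharpoonup Sx$. By the ergodic theorem, condition (i) holds with $\mu=\bar\mu1_{\mathcal O}+1_{\mathcal O^c}$.

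To check (ii), let $(w_\varepsilon)$ be null. For fixed $k$, write
$$\int\theta e_\varepsilon:Dw_\varepsilon=\int\theta\theta_kDv_\varepsilon:Dw_\varepsilon+\int_{\mathcal O^c}\theta S:Dw_\varepsilon+\int_{\mathcal O}\theta(1-\theta_k)Dv_\varepsilon:Dw_\varepsilon .$$
For small $\varepsilon$, the field $[\theta\theta_kw_\varepsilon]$ is rigid on all particles. So the first term tends to zero by (16). The second tends to zero by weak convergence. The third has upper limit at most $C\|1-\theta_k\|_{L^2(\mathcal O)}$ in absolute value, which is small for large $k$.

By Proposition 6, $(I_\varepsilon)$ almost surely has effective viscosity $\mu$.

### 6.2 Reading $\bar\mu$ from a spherical sample

Take $\mathcal O=B$. By (11), we have $A_\mu(u^S-h\,j_0S)=u^S$ when $h=(\bar\mu-1)(1-\frac25h)$. Equivalently,
$$h=\frac{5(\bar\mu-1)}{2\bar\mu+3},\qquad\bar\mu=\frac{5+3h}{5-2h}.\tag{17}$$
Thus $\|Q_{I_\varepsilon}u^S\|^2=\langle u^S,Q_{I_\varepsilon}u^S\rangle\to h|B||S|^2$ almost surely. Write $B_R=B(0,R)$. By scaling and dominated convergence,
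$$h_R(z):=\frac{\mathbb E\,F(\omega\cap B_R)}{|B_R|}\longrightarrow h(z)\qquad(R\to\infty)\tag{18}$$
for all small real $z>0$.

### 6.3 A bound for complex activity

We show that $h_R$ extends holomorphically to a disc $|z|<z_0$, with $|h_R|\le C$, where $z_0$ and $C$ do not depend on $R$.

*Reduction to polymers.* Take a finite box $\Lambda\subset\mathbb Z^3$ whose cubes cover $B_{R+r}$. In case (G), consider the Gibbs measure on these cubes with free boundary conditions, and put $\tilde g=g$. In case (M), consider the underlying Poisson process on these cubes, and put $\tilde g=1$.

The multiset of occupied sites splits uniquely into a compatible set $\Gamma$ of polymers. If $\gamma$ has sites $q_1,\dots,q_n$, and the site $q$ has multiplicity $n_q$, put
$$\lambda(\gamma)=\frac1{\prod_qn_q!}\int_{\prod_i(q_i+[0,1)^3)}\ \prod_{i<k}\tilde g(|y_i-y_k|)\,dy .$$
Then $\lambda(\gamma)\le C^{|\gamma|}$. In case (G) this holds because the hard core bounds the number of points that interact with a given one. We discard polymers with $\lambda(\gamma)=0$.

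Points of compatible polymers do not interact. So $\Gamma$ has probability proportional to $\zeta^\Gamma$, where $\zeta(\gamma)=z^{|\gamma|}\lambda(\gamma)$. Given $\Gamma$, the positions and ages $y_\gamma$ in the different polymers are independent, and *their laws depend only on $\gamma$, not on $z$*. We may therefore sample all the $y_\gamma$ independently in advance.

Fix such a sample. In case (M), the thinning is decided within each polymer, since $r\ge r_0$. Let $I_\gamma$ be the union of the unit balls centred at the retained points of $y_\gamma$ that lie in $B_R$. This is a cluster at scale 1, with $n_\gamma=|\gamma|$, with $x_\gamma$ a site of $\gamma$, and with $C_0=C_0(r)$.

Compatible polymers have disjoint sets $U_\gamma$. Put $W_\gamma=W(I_\gamma)$. The closed span of the $W_\gamma$, $\gamma\in\Gamma$, is $W(\bigcup_{\gamma\in\Gamma}I_\gamma)$.

*Verification of (2) and (3).* For $u\in H$, let $\Psi$ be the potential on $B_\gamma$ of $u$ minus its mean, and put $\tau_\gamma u=\operatorname{curl}(\chi_\gamma\Psi)$. This field is supported in $U_\gamma$, and $u-\tau_\gamma u$ is rigid on $I_\gamma$. By (10),
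$$\|\tau_\gamma u\|\le C|\gamma|^2\|\nabla u\|_{L^2(B_\gamma)}.$$
A given point lies in $B_\gamma$ for at most $Cn^3\Delta^n$ polymers of size $n$. So, for $L=L(r)$ large enough,
$$\sum_\gamma L^{-2|\gamma|}\|\tau_\gamma u\|^2\le C\sum_{n\ge1}n^7\Delta^nL^{-2n}\|u\|^2\le\|u\|^2.\tag{19}$$
For $w_\gamma\in W_\gamma$ we have $\langle\sum w_\gamma,u\rangle=\sum\langle w_\gamma,\tau_\gamma u\rangle$. Cauchy–Schwarz and (19) give (2).

For compatible $\Gamma$, put
$$v=\sum_{\gamma\in\Gamma}L^{-2|\gamma|}\tau_\gamma w_\gamma,\qquad s=\sum_{\gamma\in\Gamma}L^{-2|\gamma|}\|w_\gamma\|^2 .$$
The terms of $v$ have disjoint supports, and $\|\tau_\gamma\|\le L^{|\gamma|}$ by (19). Hence $\|v\|^2\le s$. For $\gamma'\ne\gamma$ in $\Gamma$, the field $\tau_{\gamma'}w_{\gamma'}$ vanishes on $I_\gamma$, so it is orthogonal to $W_\gamma$. Therefore $\langle\sum_{\gamma\in\Gamma}w_\gamma,v\rangle=s$, and (3) follows by Cauchy–Schwarz.

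*Conclusion.* Choose $z_0$ so that $|\zeta(\gamma)|\le\epsilon(L,r)^{|\gamma|}$ for $|z|<z_0$. First keep only the polymers in $\Lambda$ of size at most $k$. Apply Theorem 3, test it with the fields $Ru^{S_\alpha}(\cdot/R)$, whose squared norms are $O(R^3)$, and average over the sample $(y_\gamma)$.

The resulting approximation of $h_R$ is holomorphic on $|z|<z_0$ and bounded by a constant independent of $k$, $\Lambda$ and $R$. For small real $z>0$, it converges to $h_R(z)$ as $k\to\infty$ and then $\Lambda\uparrow\mathbb Z^3$. Vitali's theorem gives the claimed extension of $h_R$.

By (18) and Vitali's theorem again, $h_R$ converges locally uniformly on $|z|<z_0$ to a holomorphic extension of $h$, with $h(0)=0$. By (17), $\bar\mu$ is holomorphic near $z=0$, and hence near $\phi=0$. This proves that the series for $\bar\mu$ converges, with $|c_k|\le C^k$.

### 6.4 The coefficients

For a finite set $Y$, put $\delta F(Y)=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}F(Y')$. By Möbius inversion,
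$$h_R=\frac1{|B_R|}\sum_{n\ge1}\frac1{n!}\int_{B_R^n}\delta F(\{x_1,\dots,x_n\})\,\rho_n\,dx.\tag{20}$$
The sum is finite because of the hard core, and its $n$th term is $O_R(\phi^n)$. By §6.3, each Taylor coefficient of $h$ is the limit of the corresponding coefficient of (20). So $c_k$ is determined by flows around at most $k$ spheres.

By (11) and (13), $\delta F(\{x\})=\frac52|B|$. By the definition of $J$, it follows that $\delta F(\{x,y\})=5|B|J(|x-y|)$. The function $J$ is bounded on bounded intervals, including near contact, because $\|Q_I\|\le1$.

For two spheres at a large distance $d$, (12) gives $\|\mathcal K\|=O(d^{-3})$. With $s=(S,S)\in\mathcal E^2$, (13) gives
$$\|Q_Iu^S\|^2=5|B||S|^2-\tfrac{25}4\langle s,\mathcal Ks\rangle+O(d^{-6}).$$
The middle term vanishes when summed over $S=S_\alpha$, because $\operatorname{tr}K=0$. Thus $J(d)=O(d^{-6})$.

Insert $\rho_1=\phi/|B|$ and $\rho_2=\phi^2g/|B|^2+O(\phi^3)$ into (20). This gives
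$$h_R=\tfrac52\phi+\frac{5\phi^2}{2|B||B_R|}\int_{B_R}\int_{B_R}(Jg)(|x-y|)\,dx\,dy+O_R(\phi^3).$$
Passing to the limit in the Taylor coefficients,
$$h=\tfrac52\phi+\tfrac{15}2\phi^2\int_2^\infty J(r)g(r)r^2\,dr+O(\phi^3).$$
Finally, (17) gives $\bar\mu=1+h+\frac25h^2+O(h^3)$. This yields Einstein's coefficient $\frac52$ and the stated value of $c_2$. ∎
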